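\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Piv}{\mathrm{Piv}}

\title{The special surface transition of high-dimensional Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical percolation in a half-space of $\mathbb Z^d$, $d>6$, when the edges of the boundary hyperplane have their own parameter $s$. Assuming only the usual estimate on the full-space two-point function, we prove that the surface undergoes a sharp and continuous phase transition at some $s_*>p_c$. We determine the two-point function up to logarithmic factors, uniformly in $p_c\le s\le s_*$. It behaves as the Green function with a Robin boundary condition of length $(s_*-s)^{-1}$, and so as the Neumann Green function at $s_*$. This establishes the mean-field picture of ordinary, special and extraordinary transitions. The case $s=p_c$ is due to Panis and Schapira. The proof is non-perturbative.
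\end{abstract}

\section{Introduction}

Let $d>6$. We equip $\mathbb Z^d$ with the edges $\{x,y\}$ such that $0<\Vert x-y\Vert_1\le L$. The choice $L=1$ is the nearest-neighbour model, and $L>1$ is the spread-out model. Let $p_c$ be the critical parameter of bond percolation on this graph. Write $|\cdot|$ for the $\ell^\infty$ norm and $\langle x\rangle=1+|x|$. Our only assumption concerns the critical two-point function of the full space:
\begin{equation}\tag{$*$}\label{star}
\tau_{\mathbb Z^d}(x,y)\asymp\langle x-y\rangle^{2-d}.
\end{equation}
It is a theorem when $L=1$ and $d\ge11$ \cite{Har08,FvdH17}, and when $d>6$ and $L$ is large \cite{HHS03}.

Let $\HH=\{x\in\mathbb Z^d:x_1\ge0\}$, and let $\Sigma=\{x\in\mathbb Z^d:x_1=0\}$ be its \emph{surface}. Denote by $\sigma(x,y)$ the probability, at $p_c$, that $x$ and $y$ are connected inside $\HH$. After partial results in \cite{CH20,CHS23}, its order was found by Panis and Schapira. Below, $B_n(x)=\{y\in\HH:|y-x|\le n\}$, and $\partial B_n(x)$ is the set of its vertices that have a neighbour in $\HH\setminus B_n(x)$.

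\begin{Prop}[{\cite[Theorem 1.4 and Proposition 2.2]{PS25}}]\label{prop:PS}
Let $d>6$ and assume \eqref{star}. For all $x,y\in\HH$ and $n\ge1$,
\begin{gather}
\sigma(x,y)\asymp\frac{(1+\min(x_1,|x-y|))\,(1+\min(y_1,|x-y|))}{\langle x-y\rangle^{d}},\label{eq:sigma}\\
\sum_{u\in\partial B_n(x)}\PP_{p_c}[x\lra u\text{ in }B_n(x)]\lesssim\frac{1+\min(x_1,n)}{n}.\label{eq:pioneers}
\end{gather}
\end{Prop}

Thus the surface acts as a Dirichlet boundary. In the theory of surface critical phenomena \cite{Die86}, this is the first of three possible behaviours. To see the others, call an edge a \emph{surface edge} if both of its endpoints lie in $\Sigma$. Let $\PP_s$ be the product measure on the edges of $\HH$ with parameter $s$ on surface edges and $p_c$ on all other edges. Set
\[
\tau_s(x,y)=\PP_s[x\lra y],\qquad \chi(s)=\sum_{y\in\Sigma}\tau_s(0,y),\qquad s_*=\inf\{s:\PP_s[0\lra\infty]>0\}.
\]
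The prediction is as follows \cite{DE81,DL89}. For $s<s_*$, the behaviour is that of $\sigma$ (the \emph{ordinary} transition). For $s>s_*$, an infinite cluster lies along the surface (the \emph{extraordinary} transition). The point $s_*$ is multicritical and has exponents of its own (the \emph{special} transition). For $d>6$ these should be the exponents of a reflected random walk.

Percolation with an enhanced subspace was studied rigorously in \cite{NW97,IJM15}, and sharpness of the surface transition of the Ising model is treated in \cite{GLMX26}. We know of no earlier rigorous description of the special transition of percolation. Our first result gives the phase diagram.

\begin{Thm}\label{thm:phase}
Let $d>6$ and assume \eqref{star}. Then $p_c<s_*<1$, and the following hold.
\begin{enumerate}
\item[$(a)$] There is no infinite cluster under $\PP_{s_*}$, and $\chi(s)\asymp(s_*-s)^{-1}$ uniformly in $s\in[p_c,s_*)$.
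\item[$(b)$] If $s\in[p_c,s_*)$, then $\tau_s(x,y)\asymp\sigma(x,y)$ for all $x,y\in\HH$, with constants depending on $s$.
\item[$(c)$] If $s>s_*$, then $\PP_s[x\lra\infty]\asymp(1+x_1)^{-2}$ for all $x\in\HH$, with constants depending on $s$.
\end{enumerate}
\end{Thm}

Our main result describes the special point and the whole crossover leading to it.

\begin{Thm}\label{thm:main}
Let $d>6$ and assume \eqref{star}. There exist $c,C>0$ such that the following holds for all $s\in[p_c,s_*]$ and $x,y\in\HH$. With $\ell=(s_*-s)^{-1}\in[1,\infty]$ and $r=2+|x-y|$,
\[
\frac{c}{(\log r)^{C}}\,\Gamma_\ell(x,y)\le\tau_s(x,y)\le C(\log r)^C\,\Gamma_\ell(x,y),\quad\text{where}\quad
\Gamma_\ell(x,y):=\frac{\min(x_1+\ell,r)\min(y_1+\ell,r)}{r^d}.
\]
In particular, $\tau_{s_*}(x,y)=|x-y|^{2-d+o(1)}$ uniformly over $x,y\in\HH$ as $|x-y|\to\infty$.
\end{Thm}

\begin{Coro}\label{cor:arm}
In the same setting, $\PP_s[0\lra\HH\setminus B_n(0)]$ equals $\min(\ell,n)\,n^{-3}$ up to a factor $(\log n)^{\pm C}$ and constants. The boundary one-arm exponent is therefore $3$ below $s_*$ and $2$ at $s_*$.
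\end{Coro}

\begin{Rem}
The function $\Gamma_\ell$ has the order of the half-space Green function with boundary condition $u=\ell\,\partial_1u$. We expect the logarithms in Theorem \ref{thm:main} to be unnecessary, but we do not prove this.
\end{Rem}

The difficulty is that \eqref{star} gives no information about $\PP_{s_*}$ near $\Sigma$. The enhancement is not small, and for $d=7$ the surface is itself six-dimensional, so no diagrammatic bound is available at the outset. We show instead that any excess of connectivity near $\Sigma$ is amplified by the bulk until it creates an infinite cluster.

This scheme is modelled on Hutchcroft's work on long-range percolation \cite{Hut22}, with critical bulk clusters in the role of long edges. Such clusters are not independent of the sets they link, and they attach inefficiently to dense sets. We handle the dependence with two reversed BK inequalities. As in \cite{PS26}, they are obtained by marking a pivotal edge, but a last-exit decomposition replaces the theory of regular points. Related uses of capacity and sprinkling appear in \cite{AS26,GHL26}. Dense clusters are excluded with the fluctuation bound of Aizenman, Kesten and Newman \cite{AKN87}.

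\paragraph{Notations.} We write $x=(x_1,x_\perp)$ and call $x_1$ the \emph{depth} of $x$. Translations by elements of $\Sigma$ are called \emph{lateral}. Let
\[
B_r=B_r(0),\qquad \Sigma_r=\Sigma\cap B_r,\qquad \LL_r=\{x:r\le x_1\le2r\},\qquad Q_r=\{x\in\LL_r:|x_\perp|\le r\}.
\]
The cluster of $x$ is $K_x$. For a finite set $A$, with $K$ ranging over all clusters, let
\[
X(A)=\max_K|K\cap A|,\qquad W(A)=\sum_{x,y\in A}\PP[x\lra y]=\EE\sum_K|K\cap A|^2 .
\]
Unless stated otherwise, the constants in $\lesssim$ and $\asymp$ depend only on $d$ and $L$. Each argument takes place at a large scale $\lambda$, and $f\preceq g$ means $f\le C(\log\lambda)^Cg$. When several scales occur, their logarithms are comparable. We write $\err$ for any quantity bounded by $C\exp(-c\log^2\lambda)$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\err$. Polynomial factors and unions of polynomially many events are absorbed in $\err$.

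\paragraph{Standard tools.} We use the FKG and BK inequalities and Russo's formula \cite{Gri99}, and the tree-graph inequality \cite{AN84}. In infinite volume, Russo's formula is used only as a lower bound on the derivative of a monotone function. Kozma and Nachmias \cite{KN11} proved under \eqref{star} that, in $\mathbb Z^d$ at $p_c$,
\begin{equation}\label{eq:KN}
\PP[0\text{ is connected to distance }n]\lesssim n^{-2}.
\end{equation}
Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Hut21} implies that, for every product measure, every finite $A\neq\emptyset$ and every $\alpha\ge1$,
\begin{equation}\label{eq:tight}
\PP\big[X(A)>\alpha\,\EE X(A)\big]\lesssim e^{-c\alpha},\qquad \PP\big[X(A)<\alpha^{-1}\EE X(A)\big]\lesssim\alpha^{-1}.
\end{equation}
In particular, $X(A)\le\sqrt{W(A)}\,\log^2\lambda$ w.o.p.

\section{Proof of Theorems \ref{thm:phase} and \ref{thm:main}}

From now on, $d>6$ and \eqref{star} holds. Call $s\ge p_c$ \emph{non-percolating} if $\PP_s$ has no infinite cluster. Such values are bounded away from $1$, since $\Sigma$ contains a copy of $\mathbb Z^{d-1}$. Edges other than surface edges are \emph{bulk edges}, and a \emph{bulk path} is a self-avoiding path made of bulk edges. By \eqref{eq:KN}, every infinite cluster meets $\Sigma$ infinitely often. Hence $s$ is non-percolating whenever $\chi(s)<\infty$.

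We record some consequences of Proposition \ref{prop:PS}. Summing \eqref{eq:sigma} gives
\begin{equation}\label{eq:plane}
\sum_{y:\,y_1=t}\sigma(x,y)\lesssim1+\min(x_1,t).
\end{equation}
If $n\ge8L$ and $|u-v|\le n/2$, then \eqref{eq:sigma}, \eqref{eq:pioneers} and BK give
\begin{equation}\label{eq:exit}
\PP_{p_c}[\text{an open self-avoiding path from $u$ to $v$ leaves }B_n(u)]\lesssim(1+u_1)(1+v_1)n^{-d}.
\end{equation}
Cutting a path at its first and last visits to $\Sigma$ gives
\begin{equation}\label{eq:firstlast}
\tau_s(x,y)\le\sigma(x,y)+\sum_{u,v\in\Sigma}\sigma(x,u)\tau_s(u,v)\sigma(v,y).
\end{equation}
The same inequality holds for any product measure dominated by $\PP_s$.

An \emph{excursion} is a self-avoiding path that meets $\Sigma$ exactly at its two endpoints. A surface edge counts as an excursion. Let $\mathcal J_N(u,v)$ be the probability that $u$ and $v$ are joined by an open excursion of diameter larger than $N$. By \eqref{eq:sigma} and \eqref{eq:exit},
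\begin{equation}\label{eq:J}
\mathcal J_N(u,v)\lesssim(1+N+|u-v|)^{-d}.
\end{equation}
For $u,v\in\Sigma$, let $t_N(u,v)$ be the probability that $u$ and $v$ are joined by an open self-avoiding path whose excursions all have diameter at most $N$. Set
\[
\chi_N=\sum_{y\in\Sigma}t_N(0,y),\qquad \chi_{N,R}=\sum_{y\in\Sigma}\PP_s\big[0\lra y\text{ in }B_R\cap\{x_1\le N\}\big].
\]
Cutting a path at its excursions of diameter larger than $N$ gives
\begin{equation}\label{eq:series}
\chi(s)\le\sum_{k\ge0}\chi_N^{k+1}j_N^k,\qquad j_N:=\sum_{v\in\Sigma}\mathcal J_N(0,v)\lesssim N^{-1}.
\end{equation}

The theorems rest on three propositions, which are proved in the following sections. In all three, $s$ is non-percolating and the constants are uniform in $s$. The first is the key a priori bound.

\begin{Prop}\label{prop:key}
For all large $N$ and all $R\le N^{1.01}$, one has $\chi_{N,R}\preceq N$.
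\end{Prop}

Let $\varepsilon_\lambda=\lambda^{-2}(\log\lambda)^{-3}$, and let $C_0$ be the constant of Lemma \ref{lem:g} below. A product measure $\PP$ is \emph{$\lambda$-admissible} if its parameters are at most those of $\PP_s$, and are at least $p_c-2\varepsilon_\lambda$ on the bulk edges of $B_{C_0\lambda}$. The second proposition says that the surface points of a cluster generate as many bulk points as the BK inequality suggests.

\begin{Prop}\label{prop:transport}
Let $\PP$ be $\lambda$-admissible. For all $x\in\HH$ and $Z\subset B_{2\lambda}$,
\[
\Big(\min_{u\in\Sigma_\lambda}\sum_{z\in Z}\sigma(u,z)\Big)\,\EE|K_x\cap\Sigma_\lambda|\preceq\EE|K_x\cap Z|+\err.
\]
For $Z=Q_\lambda$, the minimum is of order $\lambda$.
\end{Prop}

The third says that distinct clusters visiting the same deep region produce many pivotal edges. For $\lambda^{1/2}\le\rho\le\lambda$, set
\[
\Lambda=B_{C_0\lambda}\cap\{x_1\ge\rho/2\},\qquad \Piv(x,y)=\sum_{e\subset\Lambda}\PP[e\text{ is pivotal for }x\lra y].
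\]

\begin{Prop}\label{prop:touch}
Let $\PP$ be $\lambda$-admissible and let $S\subset B_{2\lambda}\cap(\LL_\rho\cup\LL_\lambda)$. For all $x,y\in\HH$,
\[
\EE\big[|K_x\cap S|\,|K_y\cap S|;\ x\nlra y\big]\preceq\lambda^{d+2}\rho^{-2}\,\Piv(x,y)+\err.
\]
\end{Prop}

We also need two elementary lemmas. The first is a version of the classical finite-size criterion, see \cite{DCT16}.

\begin{Lem}\label{lem:lateral}
There exists $C>0$ such that the following holds for $R\ge2N\ge4$. If $\varphi:=C\chi_{N,R}(\log N)/R\le1/2$, then $t_N(0,y)\le\varphi^{\lfloor|y|/R\rfloor}$ for all $y\in\Sigma$, and $\chi_N\le2\chi_{N,R}$.
\end{Lem}
\begin{proof}
For an integer $0\le k\le R-N$, let $\varphi_k$ be the sum of $\PP_s[0\lra u\text{ in }B_R\cap\{x_1\le N\}]\,\mathcal J_0(u,v)$ over $u\in\Sigma_k$ and $v\in\Sigma\setminus\Sigma_k$ with $|u-v|\le N$. A pair $(u,v)$ contributes to at most $|u-v|$ values of $k$. So $\sum_k\varphi_k\lesssim\chi_{N,R}\log N$ by \eqref{eq:J}, and some $k$ has $\varphi_k\le\varphi$.

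Cut a path counted by $t_N$ at its first excursion ending outside $\Sigma_k$. For $|y|\ge R$, BK gives $t_N(0,y)\le\varphi\max_{v\in\Sigma_R}t_N(v,y)$. Iterating proves the first claim and shows that $\chi_N<\infty$. The same decomposition gives $\chi_N\le\chi_{N,R}+\varphi\chi_N$.
\end{proof}

\begin{Lem}\label{lem:length}
Let $A\subset\HH$ and $G=\sup_w\sum_{z\in A}\tau_s(w,z)$. The probability that some open self-avoiding path started at a given vertex has $n$ or more vertices in $A$ is $\lesssim e^{-cn/G}$. The same holds for bulk paths, with $\sigma$ in place of $\tau_s$.
\end{Lem}
\begin{proof}
Call $x$ the starting vertex. Such a path provides $\binom nk$ sequences $z_1,\dots,z_k\in A$ for which $\{x\lra z_1\}\circ\dots\circ\{z_{k-1}\lra z_k\}$ occurs. By BK, the expected number of such sequences is at most $G^k$. Apply Markov's inequality with $k=\lfloor n/(eG)\rfloor$.
\end{proof}

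By \eqref{eq:plane} and Lemma \ref{lem:length}, the following holds w.o.p.:
\begin{equation}\label{eq:length}
\text{for all $t\ge1$, every open bulk path in $B_{C_0\lambda}$ has at most $t^2\log^2\lambda$ vertices of depth $\le t$.}
\end{equation}

\subsection{Upper bounds}

Let $s$ be non-percolating, and write $\chi=\chi(s)\in[1,\infty]$. Apply Proposition \ref{prop:key} and Lemma \ref{lem:lateral} with $R=N(\log N)^{C_1}$, where $C_1$ is large. With $N(r):=r(\log r)^{-C_1-2}$, we obtain for large $N$ and $r$
\begin{equation}\label{eq:chiN}
\chi_N\preceq\min(\chi,N),\qquad \sum_{y\in\Sigma:\,|y|\ge r/2}t_{N(r)}(0,y)=\err.
\end{equation}
Decomposing a path according to its excursion of largest diameter, and using \eqref{eq:J}, gives
\begin{equation}\label{eq:longest}
\tau_s(0,y)\le t_N(0,y)+C\sum_{k\ge0}\chi_{2^{k+1}N}^2\,(2^kN)^{-d},\qquad y\in\Sigma.
\end{equation}
Taking $N=N(r)$ with $r=2+|y|$, we get
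\begin{equation}\label{eq:surface}
\tau_s(0,y)\lesssim(\log r)^C\min(\chi,r)^2r^{-d},\qquad y\in\Sigma.
\end{equation}

Now let $x,y\in\HH$ and $r=2+|x-y|$. For $a\ge1$ and $w\in\Sigma$, put $P_a(w)=a(a+|w|)^{-d}$. By \eqref{eq:sigma}, $\sigma(x,u)\lesssim P_{1+x_1}(u-x_\perp)$ for $u\in\Sigma$. Moreover $\Vert P_a\Vert_1\lesssim1$ and $P_a*P_b\lesssim P_{a+b}$. The sum in \eqref{eq:firstlast} is thus
\[
\lesssim\sum_{w\in\Sigma}\tau_s(0,w)P_h(z-w),\qquad h=2+x_1+y_1,\quad z=y_\perp-x_\perp.
\]
Let $r'=h+|z|\ge r$. If $|w|\le r'/2$, then $P_h(z-w)\lesssim h(r')^{-d}$. If $|w|>r'/2$, we use \eqref{eq:surface} pointwise. The sum is therefore
\begin{equation}\label{eq:conv}
\lesssim(\log r')^C\min(\chi,r')\big(h+\min(\chi,r')\big)(r')^{-d}.
\end{equation}
If $\min(x_1,y_1)\ge r$, this is $\lesssim(\log r)^Cr^{2-d}$. Otherwise $r'\asymp r$. In both cases,
\begin{equation}\label{eq:upper}
\tau_s(x,y)\lesssim(\log r)^C\,\Gamma_{\chi}(x,y).
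\end{equation}

Next we bound the one-arm probability. Cut a self-avoiding path from $0$ to $\HH\setminus B_n$ at its visits to $\Sigma$, and let $N=N(n)$. If every piece has diameter at most $N$, then the second estimate of \eqref{eq:chiN} applies. Otherwise, consider the first longer piece. By \eqref{eq:pioneers} and \eqref{eq:KN}, a given point of $\Sigma$ starts an open bulk path of diameter larger than $N$ with probability $\lesssim N^{-3}$. Hence
\begin{equation}\label{eq:arm}
\PP_s[0\lra\HH\setminus B_n]\lesssim\chi_NN^{-3}+\err\preceq\min(\chi,n)\,n^{-3}.
\end{equation}

\subsection{The phase diagram}

\begin{proof}[Proof of Theorem \ref{thm:phase}$(a)$]
One obtains $\PP_{s+\delta}$ from $\PP_s$ by opening each surface edge independently with probability $\delta/(1-s)$. Cutting paths at the added edges gives $\chi(s+\delta)\le\sum_k(C\delta)^k\chi(s)^{k+1}$ for $s\le s_*$. Consequently $s_*-s\gtrsim1/\chi(s)$. Since $\chi(p_c)<\infty$ by \eqref{eq:plane}, we get $s_*>p_c$.

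The bound $\PP_s[0\lra\HH\setminus B_n]\preceq n^{-2}$ is uniform in $s<s_*$, and the event depends on finitely many edges. The bound thus holds at $s_*$, so $s_*$ is non-percolating.

It remains to show $\chi(s)\lesssim(s_*-s)^{-1}$, for which we follow \cite{AN84}. Lower the parameter of all bulk edges to $p<p_c$, and write $\tau$ and $\tilde\chi(s)$ for the resulting two-point function and surface susceptibility. In this model $j_N$ decays exponentially in $N$, by sharpness of the phase transition on $\mathbb Z^d$. So \eqref{eq:series} and \eqref{eq:chiN} show that $\tilde\chi(s_*)<\infty$. By \eqref{eq:plane} and \eqref{eq:firstlast}, $\sup_w\sum_{y\in\Sigma}\tau(w,y)\lesssim\tilde\chi$.

Let $u=k\mathbf e_2$ and condition on $K_0$. By BK, deleting $K_0$ lowers $\tau(u,y)$ by at most $\sum_{w\in K_0}\tau(u,w)\tau(w,y)$. The tree-graph inequality then gives
\[
\sum_{x,y\in\Sigma}\PP[x\lra0,\ u\lra y,\ 0\nlra u]\ge\tilde\chi^2\Big(1-C\sum_{v,w}\tau(0,v)\tau(v,w)\tau(w,u)\Big).
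\]
By \eqref{eq:upper}, $\tau(x,y)\lesssim\langle x-y\rangle^{2.1-d}$, so the last sum is $\lesssim k^{6.3-d}$. Fix $k$ so that the bracket exceeds $1/2$.

On the event on the left, open the $k$ surface edges of the segment from $0$ to $u$ one at a time. One of them is pivotal for $x\lra y$ when it is opened. Finite energy, lateral invariance and Russo's formula give $\tilde\chi'\gtrsim\tilde\chi^2$ almost everywhere on $[p_c,s_*]$. Hence $1/\tilde\chi(s)\gtrsim s_*-s$ uniformly in $p$, and we let $p\uparrow p_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}$(b)$]
The lower bound holds by monotonicity. For the upper bound, let $y\in\Sigma$ be far from $0$, and apply Lemma \ref{lem:lateral} with $R=2N=|y|/(2d)$. As $\chi<\infty$, it gives $t_N(0,y)\le(C\chi N^{-1}\log N)^{2d}\le|y|^{-d}$. By \eqref{eq:longest}, $\tau_s(0,y)\le C(s)\langle y\rangle^{-d}$. The computation leading to \eqref{eq:conv} now bounds the sum in \eqref{eq:firstlast} by $C(s)h(r')^{-d}$, which is at most $C'(s)\sigma(x,y)$.
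\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}$(c)$]
We may take $x=t\mathbf e_1$ with $t\ge1$. An infinite cluster meets $\Sigma$, so \eqref{eq:KN} gives the upper bound. Let $Y$ count the points $u\in\Sigma_t$ that are joined to $x$ by an open bulk path and satisfy $u\lra\infty$. Apply \eqref{eq:sigma} in $\HH+\mathbf e_1$ to the pairs $(x,u+\mathbf e_1)$. Together with FKG, this gives $\EE_sY\gtrsim\PP_s[0\lra\infty]$. The tree-graph inequality and \eqref{eq:sigma} give
\[
\EE_sY^2\le\sum_w\sigma(x,w)\Big(\sum_{u\in\Sigma_t}\sigma(w,u)\Big)^2\lesssim t^2 .
\]
The second moment method concludes the proof.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We now know that every $s\in[p_c,s_*]$ is non-percolating and that $\chi\asymp\ell$. So \eqref{eq:upper} is the upper bound. The lower bound follows from \eqref{eq:sigma} if $r$ is bounded or if $\min(x_1,y_1)\ge r$. We may thus assume that $r$ is large and, after a lateral translation, that $x,y\in B_{2r}$. Let $\lambda=10r$ and $Q=Q_\lambda$.

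By \eqref{eq:series}, either $\chi_N\gtrsim N$ or $\chi\le2\chi_N$. With \eqref{eq:chiN}, this gives $\EE_s|K_0\cap\Sigma_{2r}|\succeq\min(\ell,r)$. Apply Proposition \ref{prop:transport} at scale $2r$, with root $0$ and $Z=B_{4r}\cap\{z_1=x_1\}$. The minimum there is $\gtrsim1$ by \eqref{eq:sigma}. By lateral invariance,
\[
\EE_s|K_x\cap\Sigma_\lambda|\ge\EE_s|K_0\cap Z|\succeq\min(\ell,r).
\]
A second application, at scale $\lambda$ and with root $x$, gives $\EE_s|K_x\cap Q|\succeq r\min(\ell,r)$. Also $\EE_s|K_x\cap Q|\gtrsim r(1+x_1)$ by \eqref{eq:sigma}. Hence
\begin{equation}\label{eq:deepmass}
\EE_s|K_x\cap Q|\succeq r\min(x_1+\ell,r),
\end{equation}
and the same holds for $y$. By FKG and Proposition \ref{prop:touch} with $\rho=\lambda$,
\[
\EE_s|K_x\cap Q|\cdot\EE_s|K_y\cap Q|\preceq\EE_s[X(Q)^2;\ x\lra y]+r^d\,\Piv(x,y)+\err.
\]
By \eqref{eq:upper}, $W(Q)\preceq r^{d+2}$. By \eqref{eq:tight}, the first term on the right is then $\preceq r^{d+2}\tau_s(x,y)+\err$. All open pivotal edges lie on one self-avoiding path from $x$. By \eqref{eq:upper} and Lemma \ref{lem:length}, w.o.p.\ every such path has $\preceq r^2$ vertices in $B_{C_0\lambda}$. So $\Piv(x,y)\preceq r^2\tau_s(x,y)+\err$. Together with \eqref{eq:deepmass}, these bounds give $\tau_s(x,y)\succeq\Gamma_\ell(x,y)$.
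\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arm}]
The upper bound is \eqref{eq:arm}. Let $Y=|K_0\cap Q_{2n}|$. Theorem \ref{thm:main} and the tree-graph inequality give $\EE_sY\succeq n\min(\ell,n)$ and $\EE_sY^2\preceq n^5\min(\ell,n)$. The second moment method gives the lower bound.
\end{proof}

\section{Proof of Proposition \ref{prop:touch}}

\subsection{Preliminary estimates}

For an integer $0\le h\le\lambda$, let $g_h(u,v)$ be the $\PP$-probability that $u$ and $v$ are joined by an open bulk path in $B_{C_0\lambda}\cap\{x_1\ge h\}$. Clearly $g_h\le\sigma$.

\begin{Lem}\label{lem:g}
There exists $C_0$ such that, for $\lambda$ large, $\PP$ $\lambda$-admissible, and $u,v\in B_{2\lambda}$ of depth at least $h$,
\[
g_h(u,v)\gtrsim\sigma(u-h\mathbf e_1,v-h\mathbf e_1).
\]
\end{Lem}
\begin{proof}
Assume $h\ge1$, and allow $u,v\in B_{3\lambda}$. Consider critical percolation on $\{x_1\ge h\}$, and write $\sigma'$ for the right-hand side. By \eqref{eq:exit} and \eqref{eq:sigma}, connections from $u$ to $v$ that leave $B_{C_0\lambda}$ have probability $\lesssim C_0^{-d}\sigma'$. Fix $C_0$ so that this is at most $\sigma'/2$. By \eqref{eq:length}, with probability at least $\sigma'/4$ there is a connection inside $B_{C_0\lambda}$ of length $\lesssim\lambda^2\log^2\lambda$. Lowering the parameters by at most $2\varepsilon_\lambda$ keeps a chosen such path open with probability at least $1/2$.

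The case $h=0$ follows from the case $h=1$ and FKG, by joining an endpoint $u\in\Sigma$ to $u+\mathbf e_1$.
\end{proof}

Define the \emph{potential} of a set $A$ by $V_A(w)=\sum_{u\in A}\sigma(u,w)$. The next lemma shows that the deep part of a cluster has a small potential, whatever happens at the surface.

\begin{Lem}\label{lem:deep}
$(a)$ If $A\subset\{x_1\ge t\}$ has diameter $\lesssim r$, then $W(A)\lesssim r^{d+2}+t^{-4}r^{2d}$.

$(b)$ Let $\lambda^{1/2}\le t\le\lambda$. W.o.p., $V_{K\cap\LL_t\cap B_{2\lambda}}(w)\preceq1$ for all clusters $K$ and all $w\in B_{C_0\lambda}$.
\end{Lem}
\begin{proof}
If $u,v\in A$ are connected, then either they are joined by a bulk path, or they are joined to $\Sigma$ by disjoint bulk paths. By \eqref{eq:KN}, $\PP[u\lra v]\le\sigma(u,v)+Ct^{-4}$. This gives $(a)$.

For $(b)$, split $K\cap\LL_t\cap B_{2\lambda}$ into dyadic shells around $w$, and use $(a)$ together with \eqref{eq:tight}. A shell of radius $r\le t$ contributes $\preceq r^{2-d}(r^{(d+2)/2}+t^{-2}r^d)\lesssim1$. A shell of radius $r>t$ is covered by $\lesssim(r/t)^{d-1}$ sets of diameter $\lesssim t$. Each of them contains $\preceq t^{d-2}$ points of $K$, and $\sigma(u,w)\lesssim tr^{1-d}$ on the shell. So this shell also contributes $\preceq1$. There are $\lesssim\log\lambda$ shells.
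\end{proof}

Finally, fix a configuration, vertices $x,z$ and a region $U$. Call an oriented open bulk edge $(w,w')$ of $U$ \emph{marked} if, once it is closed, $w$ is connected to $x$, $z$ is not connected to $x$, and $w'$ is joined to $z$ by an open bulk path in $U$. Then
\begin{equation}\label{eq:chain}
\text{all marked edges lie on a single open bulk path in $U$.}
\end{equation}
Indeed, marked edges are pivotal for $x\lra z$, so they are totally ordered from $x$ to $z$. The first one, followed by its bulk path to $z$, must cross all the others.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:touch}]
Let $g=g_h$ with $h=\lceil\rho/2\rceil$. By Lemma \ref{lem:g}, $g(u,v)\gtrsim\rho^2\lambda^{-d}$ for $u,v\in S$. Fix disjoint sets $K,K'$, and let $\hat g$ be defined as $g$, but with paths required to avoid $K\cup K'$.

Consider a path from $u\in K$ to $v\in K'$. Let $z'$ be its first vertex in $K'$, and let $w$ be its last vertex in $K$ before $z'$. By BK,
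\[
g(u,v)\le\sum_{w\in K\cap\Lambda}\ \sum_{z'\in K'\cap\Lambda}\sigma(u,w)\Big(\mathbf 1_{w\sim z'}+\sum_{w'\sim w,\ z\sim z'}\hat g(w',z)\Big)\sigma(z',v).
\]
Sum over $u\in K\cap S$ and $v\in K'\cap S$, and take $K=K_x$, $K'=K_y$ on the event $x\nlra y$. Given these two clusters, the edges that avoid them are independent with their original law. So $\hat g(w',z)$ is the conditional probability of the corresponding connection. Lemma \ref{lem:deep}$(b)$ bounds the two potentials, and we obtain
\[
\rho^2\lambda^{-d}\,\EE\big[|K_x\cap S|\,|K_y\cap S|;\ x\nlra y\big]\preceq\EE[\mathcal N_1+\mathcal N_2;\ x\nlra y]+\err.
\]
Here $\mathcal N_1$ counts the edges of $\Lambda$ between $K_x$ and $K_y$. The variable $\mathcal N_2$ counts the pairs of edges $f=(w,w')$ and $e=(z,z')$ of $\Lambda$ such that $w\in K_x$, $z'\in K_y$, and $w'$ is joined to $z$ by an open path in $\Lambda\setminus(K_x\cup K_y)$.

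The edges counted by $\mathcal N_1$ are pivotal for $x\lra y$. Given a pair counted by $\mathcal N_2$, open $f$, which changes probabilities by a bounded factor. The cluster of $w'$ was different from $K_y$, so $e$ is now closed and pivotal for $x\lra y$. Moreover, $f$ is now marked for $(x,z,\Lambda)$. By \eqref{eq:chain} and \eqref{eq:length}, w.o.p.\ each $e$ has $\preceq\lambda^2$ possible partners $f$. Hence $\EE[\mathcal N_2;\ x\nlra y]\preceq\lambda^2\,\Piv(x,y)+\err$.
\end{proof}

\section{Proof of Proposition \ref{prop:transport}}

We first prove the inequality with a loss that depends on the density of the clusters. We then show that this loss is small when $s$ is non-percolating.

\subsection{An inequality with a loss}

For $S\subset B_{2\lambda}$, let
\[
\Theta(S)=\max_{K,\gamma}\sum_{w\in\gamma}V_{K\cap S}(w).
\]
The maximum is over clusters $K$ and open bulk paths $\gamma$ in $B_{C_0\lambda}$, single vertices included. This is an increasing function of the configuration, and it is bounded by a power of $\lambda$.

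\begin{Lem}\label{lem:loss}
Let $\PP$ be $\lambda$-admissible and let $S,Z\subset B_{2\lambda}$. If $\Theta(S)\le\Theta_0$ w.o.p., then for every $x\in\HH$,
\[
\Big(\min_{u\in S}\sum_{z\in Z}\sigma(u,z)\Big)\,\EE|K_x\cap S|\lesssim\Theta_0\,\EE|K_x\cap Z|+\err.
\]
\end{Lem}
\begin{proof}
Let $g=g_0$. Fix $z\in Z$ and a set $K$, and let $\hat g$ be defined as $g$, with paths required to avoid $K$. Cut a path from $K$ to $z$ at its last visit to $K$. By BK,
\[
\sum_{u\in K\cap S}g(u,z)\le\mathbf 1_{z\in K}V_{K\cap S}(z)+\sum_{(w,w')}V_{K\cap S}(w)\,\hat g(w',z),
\]
where the sum is over the bulk edges of $B_{C_0\lambda}$ with $w\in K$ and $w'\notin K$.

Take $K=K_x$ and take expectations. As before, $\hat g(w',z)$ is a conditional connection probability. On the corresponding event, open the edge $(w,w')$, at bounded cost. This edge becomes marked for $(x,z,B_{C_0\lambda})$, and the potential of $K_x\cap S$ can only increase. By \eqref{eq:chain},
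\[
\EE\sum_{u\in K_x\cap S}g(u,z)\lesssim\EE[\Theta(S);\ x\lra z].
\]
Sum over $z\in Z$ and use Lemma \ref{lem:g}.
\end{proof}

Applying the lemma once to each endpoint of the two-point function gives
\begin{equation}\label{eq:twice}
\Big(\min_{u\in S}\sum_{z\in Z}\sigma(u,z)\Big)^2W(S)\lesssim\Theta_0^2\,W(Z)+\err,
\end{equation}
provided that $\Theta_0$ is at most a power of $\lambda$, as it always will be.

\subsection{Growth from one scale to the next}

Fix $\kappa=1/(1000d)$ and $\eta=1/20$. For $\rho$ large, let $M=\rho^\kappa$ and $\lambda=M\rho$. Let $S$ be a union of $J\asymp M^{d-1}$ disjoint lateral translates $Q^1,\dots,Q^J$ of $Q_\rho$, all contained in $B_{2\lambda}$. For $A\subset B_{2\lambda}\cap(\LL_\rho\cup\LL_\lambda)$, define
\[
D(A)=\EE\sum_{K\ne K'}|K\cap A|^2|K'\cap A|^2,\qquad \Piv(A)=\sum_{x,y\in A}\Piv(x,y).
\]
Summing Proposition \ref{prop:touch} over $x,y\in A$ gives
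\begin{equation}\label{eq:D}
D(A)\preceq\rho^dM^{d+2}\,\Piv(A)+\err.
\end{equation}
When $D(S)$ is small, one cluster dominates all of $S$. This forces rapid growth at the next scale.

\begin{Lem}\label{lem:growth}
Let $\PP$ be $\lambda$-admissible and laterally invariant, and let $w=W(Q_\rho)$. If $D(S)\le\frac w4W(S)$, then
\[
\EE X(Q_\rho)\succeq\sqrt w\qquad\text{and}\qquad W(Q_\lambda)\succeq M^{2d-4}w.
\]
\end{Lem}
\begin{proof}
Let $K_1$ be a cluster maximising $|K\cap S|$, and let $T=\sum_{K\ne K_1}|K\cap S|^2$. Every $K\neq K_1$ satisfies $\sum_{K'\ne K}|K'\cap S|^2\ge T$, so $\EE T^2\le D(S)$. By Cauchy--Schwarz, $W(S)\le J^2w$. Therefore $\EE T\le Jw/2$. On the other hand,
\[
\sum_j\sum_K|K\cap Q^j|^2\le X(S)\max_jX(Q^j)+T.
\]
The left-hand side has mean $Jw$, and $\max_jX(Q^j)\preceq\sqrt w$ w.o.p. Hence $\EE X(S)\succeq J\sqrt w$. Since $X(S)\le\sum_jX(Q^j)$, the first claim follows. We also get $W(S)\ge(\EE X(S))^2\succeq M^{2d-2}w$.

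By Lemma \ref{lem:deep}$(b)$ and \eqref{eq:length}, $\Theta(S)\preceq\lambda^2$ w.o.p. By \eqref{eq:sigma}, $\sum_{z\in Q_\lambda}\sigma(u,z)\gtrsim\rho\lambda$ for $u\in S$. So \eqref{eq:twice} gives $W(Q_\lambda)\succeq M^{-2}W(S)$.
\end{proof}

\subsection{Absence of dense clusters}

Lemma \ref{lem:deep}$(a)$ gives $W(Q_\rho)\lesssim\rho^{2d-4}$ for every $s$. We improve this by a power.

\begin{Lem}\label{lem:sparse}
If $s$ is non-percolating, then $W(Q_\rho)\lesssim\rho^{2d-4-2\eta}$ under $\PP_s$.
\end{Lem}
\begin{proof}
We first bound $\Piv$ as in \cite{AKN87}. Let $\omega_e$ be the indicator that $e$ is open, and let $H_x$ be the sum of $\omega_e-p_c$ over the edges $e\subset\Lambda$ that meet $K_x$. The event that $x\lra y$ and that $e$ does not meet $K_x$ is independent of $\omega_e$. The covariance form of Russo's formula therefore gives
\[
p_c(1-p_c)\Piv(x,y)=\EE_s[H_x;\ x\lra y].
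\]
Explore $K_x$ one edge at a time. Then $H_x$ is the value of a centred random walk with bounded steps, stopped after $\lesssim X(\Lambda)$ steps. By Lemma \ref{lem:deep}$(a)$ and \eqref{eq:tight}, $X(\Lambda)\preceq\rho^{d-2}M^d$ w.o.p. The maximal Hoeffding inequality gives $|H_x|\preceq(\rho^{d-2}M^d)^{1/2}$ w.o.p. With \eqref{eq:D} and the choice of $\kappa$, we obtain
\begin{equation}\label{eq:AKN}
D(A)\lesssim\rho^{(3d-2)/2+0.01}\,W(A)\qquad\text{for all }A\subset B_{2\lambda}\cap(\LL_\rho\cup\LL_\lambda).
\end{equation}

Suppose that $W(Q_\rho)\ge\rho^{2d-4-2\eta}$ for some $\rho$ larger than a constant. Since $d\ge7$, we have $2d-4-2\eta\ge(3d-2)/2+0.4$, so Lemma \ref{lem:growth} applies. It gives $W(Q_\lambda)\ge\lambda^{2d-4-2\eta}$, because $M^{2\eta}$ exceeds any power of $\log\lambda$. By induction, the assumption and the conclusions of that lemma hold at every scale $\rho_k=\rho^{(1+\kappa)^k}$.

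Let $v_k=\rho_k^{d-2-2\eta}$. The first conclusion of Lemma \ref{lem:growth} and \eqref{eq:tight} give
\[
\PP_s[X(Q_{\rho_k})<v_k]\preceq\rho_k^{-\eta}.
\]
Let $A_k=Q_{\rho_k}\cup Q_{\rho_{k+1}}$. By Lemma \ref{lem:deep}$(a)$, $W(A_k)\lesssim\rho_k^{2d-4+0.01}$. By \eqref{eq:AKN}, the probability that two distinct clusters each have at least $v_k$ points in $A_k$ is at most
\[
v_k^{-4}D(A_k)\lesssim\rho_k^{-(d-6)/2+8\eta+0.02}\le\rho_k^{-0.08}.
\]
Both bounds are summable in $k$. Almost surely, for all large $k$, some cluster has at least $v_k$ points in $Q_{\rho_k}$, and the clusters obtained for $k$ and $k+1$ coincide. This common cluster is infinite, which is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
By Lemma \ref{lem:loss} and monotonicity, it suffices to show that $\Theta(\Sigma_\lambda)\preceq1$ w.o.p.\ under $\PP_s$. Set
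\[
b=d-3-\frac\eta2,\qquad \theta=\frac{2}{d-1-b}<1,\qquad a_\lambda=\sup_{1\le r\le\lambda}r^{-b}\sqrt{W(\Sigma_r)}.
\]
By \eqref{eq:tight}, w.o.p.\ every cluster has $\preceq a_\lambda r^b$ points in $\Sigma_\lambda\cap B_r(w)$, for all $w\in B_{C_0\lambda}$ and $r\ge1$. If $1+w_1\asymp t$, then $\sigma(u,w)\lesssim t\langle u-w\rangle^{-d}$ for $u\in\Sigma$. Summing over dyadic shells, and using \eqref{eq:plane} for the first term of the minimum, gives
\[
V_{K\cap\Sigma_\lambda}(w)\preceq\min(1,a_\lambda t^{b+1-d}).
\]
Together with \eqref{eq:length}, this shows that w.o.p.
\begin{equation}\label{eq:Theta}
\Theta(\Sigma_\lambda)\preceq\sum_{t\text{ dyadic}}t^2\min(1,a_\lambda t^{b+1-d})\lesssim a_\lambda^\theta.
\end{equation}
The series converges because $b<d-3$. Now apply \eqref{eq:twice} with $S=\Sigma_\lambda$ and $Z=Q_\lambda$. By Lemma \ref{lem:sparse},
\[
W(\Sigma_\lambda)\preceq\lambda^{-2}a_\lambda^{2\theta}\lambda^{2d-4-2\eta}=a_\lambda^{2\theta}\lambda^{2b-\eta}.
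\]
The factor $\lambda^{-\eta}$ absorbs the logarithms. Thus $W(\Sigma_r)\lesssim a_r^{2\theta}r^{2b}$ for every $r\ge1$, bounded values of $r$ being trivial. Taking the supremum over $r\le\lambda$ gives $a_\lambda\lesssim a_\lambda^\theta$. Since $\theta<1$ and $a_\lambda<\infty$, we get $a_\lambda\lesssim1$. Then \eqref{eq:Theta} concludes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}

For $q\le p_c$, let $\PP_{t,q}$ be obtained from $\PP_s$ by giving parameter $q$ to every edge that has an endpoint of depth larger than $t$. Let $\PP^{(\rho)}=\PP_{\rho/4,\,p_c-\varepsilon_\rho}$, which is $\rho$-admissible. In these models we can raise $q$ while remaining dominated by $\PP_s$.

\subsection{A local bound}

\begin{Lem}\label{lem:local}
If $s$ is non-percolating, then $\sum_{y\in\Sigma_{r/2}}\PP^{(r)}[0\lra y]\lesssim r^{1.01}$ for $r$ large.
\end{Lem}
\begin{proof}
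Let $w_\rho$ be the value of $W(Q_\rho)$ under $\PP^{(\rho)}$. We claim that $w_\rho\le\rho^{d+2.005}$ for all large $\rho$. Suppose that this fails at some large $\rho$, and let $\lambda$, $M$ and $S$ be as in Lemma \ref{lem:growth}.

For $q\in[p_c-2\varepsilon_\lambda,p_c-\varepsilon_\lambda]$, the measure $\PP_{\rho/4,q}$ is $\lambda$-admissible and laterally invariant. It dominates $\PP^{(\rho)}$ and is dominated by $\PP^{(\lambda)}$. All edges of $\Lambda$ have parameter $q$, so Russo's formula gives $\partial_q\log W(S)\ge\Piv(S)/W(S)$ almost everywhere.

Since $0\le\log W(S)\lesssim\log\lambda$, some $q$ in this interval satisfies $\Piv(S)\preceq\lambda^2W(S)$. For this $q$, \eqref{eq:D} gives $D(S)\preceq\rho^{d+2}M^{d+4}W(S)$. As $M^{d+4}\le\rho^{0.002}$, Lemma \ref{lem:growth} applies and yields
\[
w_\lambda\ge M^{2d-4-\eta}w_\rho.
\]
Because $2d-4-\eta>d+2.005$, the claim also fails at $\lambda$. Iterating, we get $w_{\rho_k}\ge(\rho_k/\rho)^{2d-4-\eta}$ along $\rho_k=\rho^{(1+\kappa)^k}$. This contradicts Lemma \ref{lem:sparse} and proves the claim.

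Applying Proposition \ref{prop:transport} to each endpoint, with $Z=Q_r$, gives $W(\Sigma_r)\preceq r^{-2}w_r\le r^{d+0.005}$ under $\PP^{(r)}$. The lemma follows by lateral invariance.
\end{proof}

\subsection{Conclusion}

Lemma \ref{lem:local} is not yet enough for Lemma \ref{lem:lateral}, which requires a susceptibility much smaller than the width of the box. It does allow us to use the tree-graph inequality in a box much wider than $N$.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\rho=4N$, $R=\rho^{1.01}$ and $q_0=p_c-2\varepsilon_\rho$. For $q\in[q_0,q_0+\varepsilon_\rho]$, we work under $\PP_{\rho/4,q}$ with all edges not contained in $B_R$ closed. Let $A=\Sigma_{R/2}$, and let $F(q)=W(A)$.

Choose points $c_1,\dots,c_J\in A$ on a grid of mesh $\lfloor\rho\rfloor$ so that the sets $\Sigma_\rho+c_j$ cover $A$. Then $J\asymp(R/\rho)^{d-1}$, and the boxes $B_{C_0\rho}+c_j$ lie in $B_R$ and have bounded overlap. Propositions \ref{prop:transport} and \ref{prop:touch} apply around each $c_j$, with $\lambda=\rho$. Put $Q^j=Q_\rho+c_j$ and
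\[
f=\frac{F}{J\rho^{d-1}},\qquad Z_j=\sum_K|K\cap A|\,|K\cap Q^j|,\qquad \Delta_j=\EE\sum_K|K\cap A|^2|K\cap Q^j|^2.
\]
Summing Proposition \ref{prop:transport} over $x\in A$ and over $j$ gives $\sum_j\EE Z_j\succeq\rho F$. By Cauchy--Schwarz,
\begin{equation}\label{eq:main}
\sum_j\EE Z_j^2\succeq\frac{\rho^2F^2}{J}=J\rho^{2d}f^2.
\end{equation}
Summing Proposition \ref{prop:touch} over $x,y\in A$ and over $j$, and using Russo's formula, gives
\begin{equation}\label{eq:russo}
\sum_j\big(\EE Z_j^2-\Delta_j\big)\preceq\rho^dF'+\err=J\rho^{2d-1}f'+\err.
\end{equation}

It remains to bound $\Delta_j$. The present measure is dominated by $\PP^{(4R)}$. Lemma \ref{lem:local}, \eqref{eq:plane} and \eqref{eq:firstlast} therefore give
\[
\bar m:=\max_w\EE|K_w\cap\Sigma|\lesssim R^{1.01},\qquad \bar\chi:=\max_w\EE|K_w|\lesssim R^{2.01}.
\]
The tree-graph inequality bounds a four-point function by three diagrams with five lines each. Fix one leaf in $Q^j$ and sum over the other vertices, starting from the leaves. The two lines ending in $A$ each give a factor $\bar m$, and the three others each give a factor $\bar\chi$. Hence
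\[
\Delta_j\lesssim\rho^d\,\bar m^2\bar\chi^3\lesssim\rho^{d+8.5}.
\]

If $f(q_0)\le\rho$, we already have the bound we want on $f(q_0)$. Otherwise $f>\rho$ on the whole interval. The right-hand side of \eqref{eq:main} is then at least $J\rho^{2d+2}\ge J\rho^{d+9}$, so the terms $\Delta_j$ are negligible in \eqref{eq:russo}. We obtain $f'\succeq\rho f^2$. Integrating over an interval of length $\varepsilon_\rho$ gives $1/f(q_0)\succeq\rho\,\varepsilon_\rho$. In both cases, $f(q_0)\preceq\rho$.

Finally, the measure at $q_0$ agrees with $\PP_s$ on $B_R\cap\{x_1\le N\}$, and $B_{R/4}(x)\subset B_{R/2}$ for every $x\in\Sigma_{R/4}$. Hence $F(q_0)\ge|\Sigma_{R/4}|\,\chi_{N,R/4}$, which gives $\chi_{N,R/4}\preceq N$. Since $R/4\ge N^{1.01}$ and $\chi_{N,\cdot}$ is non-decreasing, the proposition follows.
\end{proof}

\end{document}
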